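# Many random walks are at most linearly, and at least logarithmically, faster than one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Alon, Avin, Koucký, Kozma, Lotker and Tuttle conjectured that $k$ independent random walks on an $n$-vertex graph reduce the worst-case cover time by a factor that is at most $O(k)$ and, for $k\le n$, at least $\Omega(\log k)$. We prove both conjectures. The upper bound holds for every finite irreducible Markov chain, reversible or not. The lower bound holds, in a stronger form, for every reversible chain. The proofs are elementary and self-contained.

## 1. Introduction

Let $(X_j)_{j\ge0}$ be an irreducible Markov chain on a finite set $V$ of size $n\ge2$, with transition matrix $P$ and stationary law $\pi$. Write $T_A$ for the first time $j\ge0$ with $X_j\in A$, and $T_A^+$ for the first such $j\ge1$.

Run $k$ independent copies of the chain in parallel, and let $\tau_k$ be the first time by which every state has been visited by some copy. Put
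$$t_k=\max_{v}\mathbb E_{v,\dots,v}\,\tau_k,\qquad t_k^*=\max_{v_1,\dots,v_k}\mathbb E_{v_1,\dots,v_k}\,\tau_k .$$
Thus $t_k\le t_k^*$, and $t_{\rm cov}=t_1$ is the usual cover time. The *speed-up* is $S^k=t_{\rm cov}/t_k$. We also put
$$H=\max_{x,y}\mathbb E_xT_y,\qquad \rho=t_{\rm cov}/H\ge1 .$$
All logarithms are natural.

In 2007, Alon et al. [1, Conjectures 10 and 11 of the arXiv version] made two conjectures about simple random walk on an arbitrary connected graph. The implied constants are universal.

* **Conjecture A.** $S^k=O(k)$ for all $k\ge 1$.
* **Conjecture B.** $S^k=\Omega(\log k)$ for all $1\le k\le n$.

### Previous results

Alon et al. showed that, for $k\le n$, the speed-up has order $k$ on the complete graph and order $\log k$ on the cycle. So neither conjectured bound can be improved.

Towards Conjecture A, the best bound for all graphs was $S^k=O(\min\{k^2,k\log n\})$, from the work of Efremenko and Reingold [3] and of Elsässer and Sauerwald [4]. For reversible chains, Hermon and Sousi [6] proved $t_{\rm cov}=O(kt_k^*)$ in the range $k\le c\,t_{\rm cov}/t_{\rm rel}$, where $t_{\rm rel}$ is the relaxation time.

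Towards Conjecture B, Hermon and Sousi [6] proved $t_k^*=O(t_{\rm mix}+t_{\rm cov}/k)$ for reversible chains, where $t_{\rm mix}$ is the mixing time of the lazy chain. This gives no growing speed-up when $t_{\rm mix}$ and $t_{\rm cov}$ have the same order. Rivera, Sauerwald and Sylvester [11] bounded $t_k^*$ through a "partial mixing time" and found its order for several families of graphs.

Both conjectures are restated as open in [6], and to our knowledge they have remained open.

### New results

**Theorem 1.** For every finite irreducible Markov chain and every $k\ge1$,
$$t_{\rm cov}\le 3\cdot10^5\,k\,t_k .$$

**Theorem 2.** For every finite irreducible reversible Markov chain and every $k\ge1$,
$$t_k^*\le \frac{528\,H}{\log(1+k/\rho)}+72\sqrt H .$$

**Corollary 3.** Conjectures A and B are true. More precisely, for every irreducible reversible chain on $n$ states and every $1\le k\le n$,
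$$\frac{\log(1+k)}{630}\le\frac{\rho\log(1+k/\rho)}{630}\le \frac{t_{\rm cov}}{t_k^*}\le S^k\le3\cdot10^5\,k .$$

*Proof.* Some $x$ has $\pi(x)\le1/n$, so $n\le\mathbb E_xT_x^+\le1+H\le 2H$. Hence $\log(1+k/\rho)\le\sqrt n\le\sqrt{2H}$, and Theorem 2 gives $t_k^*\le630H/\log(1+k/\rho)$. The first inequality is Bernoulli's inequality $(1+k/\rho)^\rho\ge1+k$. The last is Theorem 1. ∎

We have not optimized the constants. On the cycle, Theorem 2 has the right order for every $k$, by [1, Theorem 6] and the trivial bound $t_k\ge\lfloor n/2\rfloor$. Reversibility is needed in Theorem 2, since the directed cycle has $S^k=1$.

The definition in [1] does not count the visit at time $0$. The resulting cover time lies between $t_k$ and $1+t_k^*$, so this affects only the constants.

### Method

Two of our steps have parallels in the paper of Ganapathy and Tetali [5] on lamplighter walks. They remove the mixing time from a covering estimate as follows. They ask only that the initial law dominate a multiple of $\pi$, and they control visit counts along a single trajectory by summing covariances [5, Lemmas 5 and 6]. They also compare entropy with separation distance [5, Section 3].

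The mixing time is also the obstacle in Conjectures A and B. For Conjecture A, the natural approach is to cut one long walk into $k$ independent pieces, but this costs a mixing time per piece. We instead use one covariance sum along the whole trajectory (Lemma 4), and show that this weak form of equilibrium is enough. For Conjecture B, we compare entropy with separation in the opposite direction to [5]. This shows that the law of the walk dominates a useful multiple of $\pi$ well before the walk mixes (Lemma 12).

The other ingredients are credited where they are used.

## 2. A covariance estimate

For $U\subseteq V$ let $L_t(U)=\#\{0\le j<t:X_j\in U\}$. For $x\in V$ let $f_x(y)=\mathbb E_yT_x$. Conditioning on the first step, and using $\mathbb E_xT_x^+=1/\pi(x)$, gives
$$(P-I)f_x=\frac{\mathbf 1_{\{x\}}}{\pi(x)}-1. \tag{1}$$

**Lemma 4.** For every irreducible chain and every integer $t\ge1$,
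$$\mathbb P_\pi\big(L_t(U)\le t\pi(U)-t/4\ \text{ for some }U\subseteq V\big)\le\sqrt{8H/t}.$$

*Proof.* Fix $x$ and let $I_j=\mathbf 1\{X_j=x\}$. By (1), under $\mathbb P_\pi$,
$$\operatorname{Cov}(I_j,I_{j+m})=\pi(x)\big(P^m(x,x)-\pi(x)\big)=\pi(x)^2\big(P^{m+1}f_x-P^mf_x\big)(x).$$
The sum over $m$ telescopes, and $0\le f_x\le H$. Therefore
$$\operatorname{Var}L_t(x)\le2\sum_{j=0}^{t-1}\sum_{m=0}^{t-1-j}\operatorname{Cov}(I_j,I_{j+m})\le2\pi(x)^2tH .$$
It follows that $\mathbb E_\pi\sum_x|L_t(x)-t\pi(x)|\le\sqrt{2tH}$. On the event in the lemma this sum is at least $t/2$, because the deficit on $U$ equals the excess on its complement. Apply Markov's inequality. ∎

## 3. The speed-up is at most linear

Reversibility is not assumed in this section.

### 3.1 Reduction to killed walks

As in [6, 11], it is convenient to use walks of geometric length. Fix $\theta\in(0,1)$. A *killed walk* is a path $(X_0,\dots,X_\zeta)$, where $\zeta$ is independent of the chain and $\mathbb P(\zeta\ge j)=(1-\theta)^j$. Since $\zeta$ is memoryless, killed walks have the strong Markov property.

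Sample independent killed walks from $v$ until together they cover $V$, and let $N_v$ be the number sampled. Put $N=\max_v\mathbb EN_v$, which is finite by irreducibility.

**Theorem 5.** For every $\theta\in(0,1)$, we have $t_{\rm cov}\le16386\,N/\theta$.

*Proof of Theorem 1 from Theorem 5.* Let $T=\lfloor2t_k\rfloor$ and $\theta=1/(T+1)$. Since $t_k\ge1$, we have $1/\theta\le3t_k$. By Markov's inequality, $k$ walks of $T$ steps from any common starting state cover $V$ with probability at least $1/2$.

A killed walk has $\zeta\ge T$ with probability $(1+1/T)^{-T}\ge1/e$. Group the killed walks that have $\zeta\ge T$ into successive batches of $k$. On average, at most $ek$ samples are needed to fill a batch, and at most two batches are needed to cover $V$. By Wald's identity, $N\le2ek$. Hence $t_{\rm cov}\le16386\cdot6e\cdot kt_k\le3\cdot10^5\,kt_k$. ∎

The rest of this section proves Theorem 5. Define
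$$G=\sum_{j\ge0}(1-\theta)^jP^j,\qquad q(x,y)=\mathbb P_x(T_y\le\zeta).$$
Thus $G(x,y)>0$ is the expected number of visits to $y$ by a killed walk from $x$. We write measures as row vectors. Stationarity and the strong Markov property give
$$\pi G=\pi/\theta,\qquad G(x,y)=q(x,y)G(y,y),\qquad q(x,z)\ge q(x,y)q(y,z). \tag{2}$$

**Lemma 6.** For all $x,a\in V$,
$$\mathbb E_x\sum_{j<T_a}q(X_j,a)\le1/\theta .$$
Consequently $H\le N/\theta$.

*Proof.* Let $h=q(\cdot,a)$. On $V\setminus\{a\}$ we have $h=(1-\theta)Ph$, so $Ph-h\ge\theta h$ there. Hence, for every integer $R$,
$$1\ge\mathbb E_xh(X_{T_a\wedge R})-h(x)\ge\theta\,\mathbb E_x\sum_{j<T_a\wedge R}h(X_j).$$
Letting $R\to\infty$ proves the first claim.

The expected number of killed walks from $y$ needed to hit $a$ is $1/q(y,a)$, and it is at most $N$. So $h\ge1/N$ everywhere, which gives the second claim. ∎

### 3.2 Changing the starting distribution

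Let $\mu$ be a finite measure on $V$, with total mass $|\mu|$. A *$\mu$-soup* is a collection of independent killed walks in which the numbers of walks starting at the states $x$ are independent Poisson variables with means $\mu(x)$.

The next lemma is a Poisson form of Rost's embedding theorem [12]. The proof uses the local stopping rule of Lovász and Winkler [8].

**Lemma 7.** Let $W\subseteq V$, and let $\alpha,\beta$ be finite measures with $\alpha G\le\beta G$ on $W$. Then
$$\mathbb P(\text{a $\beta$-soup covers }W)\ge\mathbb P(\text{an $\alpha$-soup covers }W).$$

*Proof.* We may assume $W\neq\emptyset$. Observe each killed walk only when it is in $W$. This gives a killed Markov chain on $W$ with kernel
$$Q(x,y)=\mathbb P_x(T_W^+\le\zeta,\ X_{T_W^+}=y),$$
whose row sums are at most $1-\theta$. The two soups become Poisson collections of $Q$-chains, with some starting intensities $\alpha'$ and $\beta'$ on $W$.

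Counting expected visits gives $\alpha'(I-Q)^{-1}=(\alpha G)|_W$, and likewise for $\beta$. Therefore $w=(\beta'-\alpha')(I-Q)^{-1}$ is nonnegative, and
$$w+\alpha'=\beta'+wQ. \tag{3}$$

Each time a chain of the $\beta'$-collection is at $x$, mark that visit independently with probability
$$r(x)=\frac{\alpha'(x)}{w(x)+\alpha'(x)},\qquad\text{where }0/0=0 .$$
Let $z(x)$ be the expected total number of visits to $x$, where each chain is counted up to and including its first mark (or until it is killed, if it has no mark). Then
$$z=\beta'+\big(z(1-r)\big)Q,$$
where $z(1-r)$ is the pointwise product. This equation has a unique solution, since its right side is a contraction in $\ell^1$. By (3), the solution is $z=w+\alpha'$.

So the first marks occur with intensity $zr=\alpha'$. By Poisson thinning and the strong Markov property, the parts of the chains from their first marks onwards form a Poisson collection of $Q$-chains with starting intensity $\alpha'$. Thus the $\beta'$-collection contains a copy of the $\alpha'$-collection as subpaths. ∎

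**Lemma 8.** For every nonzero finite measure $\mu$, a $\mu$-soup fails to cover $V$ with probability at most $4N/|\mu|$.

*Proof.* Write $u=|\mu|$ and $\bar\mu=\mu/u$. For $v\in V$ define
$$W_v=\{y:G(v,y)\le2\,\bar\mu G(y)\}.$$
By Markov's inequality,
$$\bar\mu\{v:y\in W_v\}\ge1/2\qquad\text{for every }y. \tag{4}$$

A $(u/2)\delta_v$-soup can be generated by releasing killed walks from $v$ at the points of a rate-one Poisson process on $[0,u/2]$. If we continue releasing walks indefinitely, the release time of walk number $N_v$ has mean $\mathbb EN_v\le N$. So this soup fails to cover $V$ with probability at most $2N/u$.

Let $F_v$ be the event that the $\mu$-soup fails to cover $W_v$. Lemma 7, with $\alpha=(u/2)\delta_v$ and $\beta=\mu$, gives $\mathbb P(F_v)\le2N/u$. If the $\mu$-soup misses any state, then $\sum_v\bar\mu(v)\mathbf 1_{F_v}\ge1/2$ by (4). Markov's inequality completes the proof. ∎

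### 3.3 Landmarks

We next find a set that killed walks reach easily, but that is sparse enough for a union bound.

**Lemma 9.** There are a set $A=\{a_1,\dots,a_{|A|}\}\subseteq V$ and sets $U_1,\dots,U_{|A|}\subseteq V$ with the following properties.

1. $\mathbb P_x(T_A\le\zeta)\ge1/4$ for every $x\in V$.
2. For every $i$, we have $\pi(U_i)\ge1/2$ and
$$q(x,a_i)\ge m_i:=\frac{\log(i+1)}{4N}\qquad\text{for all }x\in U_i .$$

*Proof.* **Choice of $A$.** For $x\ne y$, draw an arc $x\to y$ if $q(x,y)>1/2$. By a theorem of Chvátal and Lovász [2], every finite digraph has a set $A$ that spans no arc and can be reached from every vertex in at most two steps.

For completeness, here is the inductive proof. Delete a vertex $x$ and all its in-neighbours, and take such a set $A'$ in the remaining digraph. If $x$ has an arc into $A'$, let $A=A'$. Otherwise let $A=A'\cup\{x\}$.

For this $A$, property 1 follows from (2). Moreover,
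$$q(a,a')\le1/2\qquad\text{for all distinct }a,a'\in A. \tag{5}$$

**A counting bound.** We claim that for every $v\in V$ and $s>0$,
$$\#\{a\in A:q(v,a)\le s\}\le e^{2Ns}-1. \tag{6}$$
We use Matthews' random ordering argument [9]. Let $B$ be the set in (6), which we may assume is nonempty. Run independent killed walks from $v$, one after another. Independently, list $B$ in uniformly random order as $y_1,\dots,y_{|B|}$. Let $J_i$ be the index of the walk during which the covering of $\{y_1,\dots,y_i\}$ is completed. Then $\mathbb EJ_1\ge1/s$.

For $i\ge2$, stop at the moment when $\{y_1,\dots,y_{i-1}\}$ has just been covered. The state $y_i$ is still unvisited with probability $1/i$, because the ordering is uniform. Condition on the ordering and on the history up to this moment, and suppose that $y_i$ is unvisited. The current state lies in $A\setminus\{y_i\}$. By (5), the rest of the current walk misses $y_i$ with probability at least $1/2$. In that case the expected number of further walks needed to hit $y_i$ is at least $1/s$. Hence $\mathbb E(J_i-J_{i-1})\ge1/(2si)$, and
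$$N\ge\mathbb EJ_{|B|}\ge\frac1{2s}\sum_{i=1}^{|B|}\frac1i\ge\frac{\log(1+|B|)}{2s}.$$
This proves (6).

**Choice of the $U_i$.** For $a\in A$, let $\operatorname{med}(a)>0$ be a median of $q(\cdot,a)$ under $\pi$. If $\operatorname{med}(a)\le s$, then $\pi\{v:q(v,a)\le s\}\ge1/2$. Averaging (6) over $v\sim\pi$ therefore gives
$$\#\{a\in A:\operatorname{med}(a)\le s\}\le2(e^{2Ns}-1)\le e^{4Ns}-1 .$$
Number $A$ in nondecreasing order of medians. Taking $s=\operatorname{med}(a_i)$ shows that $\operatorname{med}(a_i)\ge m_i$. So the sets $U_i=\{x:q(x,a_i)\ge\operatorname{med}(a_i)\}$ have property 2. ∎

Fix these sets, and put
$$\ell=512N/\theta,\qquad b(a)=\lfloor\ell\pi(a)\rfloor\quad(a\in A).$$
We will show that $b(a)$ excursions from each $a\in A$ are likely to cover $V$, and that a single walk is likely to complete this many excursions within $16\ell$ steps.

### 3.4 Few excursions are needed

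An *excursion from $a\in A$* is a path $(X_0,\dots,X_{T_A^+})$ of the unkilled chain started at $a$. Place at each $a\in A$ an infinite stack of excursions from $a$, all independent. Let $\mathcal C$ be the event that the first $b(a)$ excursions of the stacks, taken together over all $a\in A$, cover $V$.

**Lemma 10.** $\mathbb P(\mathcal C)\ge3/4$.

*Proof.* Let $u=128N$, so that $\ell=4u/\theta$, and take a $u\pi$-soup. Discard the walks that miss $A$. From each remaining walk, discard the part before its first visit to $A$. What remains is a $\mu$-soup, where
$$\mu(a)=u\,\mathbb P_\pi(T_A\le\zeta,\ X_{T_A}=a).$$
The measure $\mu$ is supported on $A$, and $|\mu|\ge u/4=32N$ by Lemma 9. By Lemma 8, this $\mu$-soup covers $V$ with probability at least $7/8$.

Let $M(a)$ be the total number of visits to $a\in A$, which is the same in the two soups. Fix $a=a_i$. The number of walks that hit $a$ is Poisson with mean
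$$\lambda=u\sum_x\pi(x)q(x,a)\ge um_i/2=16\log(i+1).$$
Each of them makes an independent geometric number $Y\ge1$ of visits to $a$, with mean $\gamma=G(a,a)$. By (2), $\lambda\gamma=u\pi(a)/\theta=\ell\pi(a)/4$. Also,
$$\mathbb Ee^{Y/(2\gamma)}=\frac{1/\gamma}{e^{-1/(2\gamma)}-1+1/\gamma}\le2 ,$$
so $\mathbb Ee^{M(a)/(2\gamma)}\le e^\lambda$. Since $M(a)$ is an integer,
$$\mathbb P\big(M(a)>b(a)\big)=\mathbb P\big(M(a)>4\lambda\gamma\big)\le e^{-\lambda}\le(i+1)^{-16}.$$
These bounds sum to less than $1/8$. So, with probability at least $3/4$, a $\mu$-soup covers $V$ and visits each $a\in A$ at most $b(a)$ times.

Now construct a $\mu$-soup from the stacks. Sample its starting points, which all lie in $A$, and its lifetimes independently of the stacks. Run the walks one after another. At every visit to a state $a\in A$, remove the top excursion from the stack at $a$ and follow it. If the lifetime runs out, discard the rest of that excursion.

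Each removed excursion is fresh, so the resulting soup has the correct law. It removes exactly as many excursions from the stack at $a$ as it makes visits to $a$, and its range lies in the union of the removed excursions. Hence the event of the previous paragraph implies $\mathcal C$. ∎

### 3.5 One walk supplies the excursions

**Lemma 11.** Let $t=\lceil16\ell\rceil$. Then
$$\mathbb P_\pi\big(L_t(a)\ge b(a)+1\text{ for all }a\in A\big)\ge15/16 .$$

*Proof.* Let $\sigma_i$ be the time of visit number $b(a_i)+1$ to $a_i$. We first show that the walk is unlikely to spend much time in $U_i$ before $\sigma_i$.

Fix $i$, and write $a=a_i$, $U=U_i$ and $s=\theta m_i/2$. Property 2 of Lemma 9 implies $m_i\le1$, so $s\le1/2$. By Lemmas 6 and 9,
$$\mathbb E_xL_{T_a}(U)\le\frac1{\theta m_i}=\frac1{2s}\qquad\text{for every }x. \tag{7}$$

We turn this into an exponential moment by Khas'minskii's argument [7]. For any finite time $\sigma$, telescoping gives
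$$(1+s)^{L_\sigma(U)}=1+s\sum_{j<\sigma}\mathbf 1_U(X_j)\,(1+s)^{L_\sigma(U)-L_{j+1}(U)}. \tag{8}$$
For an integer $R$, let $\Phi_R=\max_x\mathbb E_x(1+s)^{L_{T_a\wedge R}(U)}$, which is finite. Apply (8) with $\sigma=T_a\wedge R$, and use the Markov property at time $j+1$ together with (7). This gives $\Phi_R\le1+\Phi_R/2$. Letting $R\to\infty$,
$$\mathbb E_x(1+s)^{L_{T_a}(U)}\le2\qquad\text{for every }x. \tag{9}$$

Next apply (8) with $\sigma=T_a^+$, starting from $a$. Using the Markov property, (9) and the standard identity $\mathbb E_aL_{T_a^+}(U)=\pi(U)/\pi(a)$, we get
$$\mathbb E_a(1+s)^{L_{T_a^+}(U)}\le1+2s\,\frac{\pi(U)}{\pi(a)}\le e^{2s/\pi(a)} .$$
The path up to $\sigma_i$ consists of the path up to $T_a$, followed by $b(a)\le\ell\pi(a)$ independent return trips to $a$. Hence $\mathbb E_\pi(1+s)^{L_{\sigma_i}(U)}\le2e^{2s\ell}$. Since $\log(1+s)\ge3s/4$,
$$\mathbb P_\pi\big(L_{\sigma_i}(U_i)\ge4\ell\big)\le2e^{-s\ell}=2(i+1)^{-64}.$$
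So, with probability at least $31/32$, we have $L_{\sigma_i}(U_i)<4\ell$ for all $i$.

On the other hand, Lemma 6 gives $t\ge8192N/\theta\ge8192H$. Recall that $\pi(U_i)\ge1/2$. By Lemma 4, with probability at least $31/32$ we have $L_t(U_i)>t/4\ge4\ell$ for all $i$ simultaneously.

When both events occur, $L_{\sigma_i}(U_i)<L_t(U_i)$, and so $\sigma_i<t$, for every $i$. ∎

*Proof of Theorem 5.* Start the chain from $\pi$ and run it, independently of the stacks, until it hits $A$. From then on, at each visit to $a\in A$, follow the next unused excursion in the stack at $a$. This constructs a stationary copy of the chain.

By its visit number $b(a)+1$ to $a$, the chain has completed the first $b(a)$ excursions of that stack. By Lemmas 10 and 11 and a union bound, it covers $V$ within $t-1\le16\ell$ steps with probability at least $3/4-1/16>1/2$. The same is therefore true from some fixed starting state $z$.

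From an arbitrary state, wait until the chain hits $z$ and then run it for $t-1$ more steps. The Markov property gives
$$t_{\rm cov}\le H+16\ell+t_{\rm cov}/2 .$$
By Lemma 6, $t_{\rm cov}\le2(1+8192)N/\theta=16386\,N/\theta$. ∎

This completes the proof of Theorem 1.

## 4. The speed-up is at least logarithmic

Assume now that $P$ is reversible. Write $\pi(g)=\sum_y\pi(y)g(y)$. The Dirichlet form is
$$\mathcal E(f,g)=\pi\big(g\,(I-P)f\big)=\tfrac12\sum_{y,z}\pi(y)P(y,z)\big(f(y)-f(z)\big)\big(g(y)-g(z)\big).$$
By (1), $\mathcal E(f_x,g)=\pi(g)-g(x)$. In particular $\mathcal E(f_x,f_x)=\pi(f_x)\le H$. The Cauchy–Schwarz inequality then gives the standard bound
$$\big(g(x)-\pi(g)\big)^2\le H\,\mathcal E(g,g)\qquad\text{for all $g$ and $x$}. \tag{10}$$

### 4.1 From entropy to separation

For real $t>0$, let $p_t(x,y)=e^{t(P-I)}(x,y)/\pi(y)$. This kernel is positive and symmetric.

The next lemma can be read as a universal bound on a continuous-time version of the partial mixing time of [11]. Its proof adapts Nash's argument with the logarithm of the heat kernel [10].

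**Lemma 12.** For all $x,y\in V$ and $t>0$, we have $p_t(x,y)\ge e^{-4H/t}$.

*Proof.* Fix $x$ and let $u_t=p_t(x,\cdot)$. Then $\pi(u_t)=1$ and $\partial_tu_t=(P-I)u_t$. Let
$$D(t)=-\pi(\log u_t)\ge0 .$$
This is the relative entropy of $\pi$ with respect to the law of the continuous-time chain at time $t$.

For $\alpha,\beta>0$ we have
$$\frac{(\alpha-\beta)^2}{\alpha\beta}=4\sinh^2\Big(\frac{\log\alpha-\log\beta}{2}\Big)\ge(\log\alpha-\log\beta)^2 .$$
Therefore
$$D'(t)=\mathcal E(u_t,1/u_t)\le-\mathcal E(\log u_t,\log u_t).$$
Also $u_t(x)=\pi(u_{t/2}^2)\ge1$, so $0\le D(t)\le\log u_t(x)-\pi(\log u_t)$. Applying (10) to $g=\log u_t$ gives
$$D'(t)\le-D(t)^2/H .$$
If $D(t)>0$, then $D>0$ on $(0,t]$ and $(1/D)'\ge1/H$ there. So in all cases $D(t)\le H/t$.

This holds for every $x$. By symmetry of the kernel and Jensen's inequality,
$$p_t(x,y)=\sum_z\pi(z)\,p_{t/2}(x,z)\,p_{t/2}(y,z)\ge\exp\Big(\pi\big(\log p_{t/2}(x,\cdot)\big)+\pi\big(\log p_{t/2}(y,\cdot)\big)\Big)\ge e^{-4H/t}.\qquad∎$$

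We return to discrete time. No aperiodicity assumption is needed.

**Lemma 13.** For all $x,y\in V$ and every integer $s\ge8\sqrt H$,
$$\mathbb P_x(T_y\le2s)\ge\tfrac14e^{-18H/s}.$$

*Proof.* Put $\xi=H/s$ and $m=\lceil2\xi\rceil\le e^{2\xi}$. By Markov's inequality, stationarity and a union bound,
$$1/2\le\mathbb P_\pi(T_y<ms)\le m\,\mathbb P_\pi(T_y<s).$$
Thus $\mathbb P_\pi(T_y<s)\ge\frac12e^{-2\xi}$.

Let $J$ be Poisson with mean $s/4$, independent of the chain. By Lemma 12, the law of $X_J$ under $\mathbb P_x$ is at least $e^{-16\xi}\pi$. So the chain visits $y$ during $[J,J+s)$ with probability at least $\frac12e^{-18\xi}$. Moreover, $\mathbb P(J>s)\le e^{-s}\,\mathbb Ee^J\le e^{-s/2}$. Hence
$$\mathbb P_x(T_y\le2s)\ge\tfrac12e^{-18\xi}-e^{-s/2}.$$
The hypothesis gives $\xi\le s/64$ and $s\ge8$. So $s/2-18\xi\ge7s/32>\log4$, and the lemma follows. ∎

### 4.2 A relay

The last step assembles one long walk from pieces of short ones. It is a sequential version of the concatenation argument in [1, Section 4].

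**Lemma 14.** Let $s\ge1$ be an integer, and suppose that $\mathbb P_x(T_y\le s)\ge p>0$ for all $x,y$. Let $m=\lceil4t_{\rm cov}/s\rceil$. If $k\ge4m/p$, then $t_k^*\le4s$.

*Proof.* Fix the $k$ starting states, and extend the $k$ walkers to an infinite sequence of independent walkers with arbitrary fixed starting states. Choose any state $z_0$.

In round $i=1,\dots,m$, inspect previously uninspected walkers in order, until one is found that hits $z_{i-1}$ by time $s$. Record the $s$ steps that this walker takes after first hitting $z_{i-1}$, and let $z_i$ be the state where they end.

By independence and the strong Markov property, the recorded pieces concatenate to a copy of the chain of length $ms\ge4t_{\rm cov}$, started at $z_0$. It covers $V$ with probability at least $3/4$.

The expected number of inspected walkers is at most $m/p\le k/4$. So, with probability at least $3/4$, only the original $k$ walkers are inspected.

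Every recorded piece lies within the first $2s$ steps of its walker. Hence $\mathbb P(\tau_k\le2s)\ge1/2$ from any starting states. Repeating this in successive blocks of $2s$ steps gives $t_k^*\le4s$. ∎

*Proof of Theorem 2.* Let
$$s=\left\lceil\max\left\{\frac{66H}{\log(1+k/\rho)},\ 8\sqrt H\right\}\right\rceil,\qquad\xi=H/s .$$
We claim that $t_k^*\le8s$. If $s\ge t_{\rm cov}$ this is clear, since $t_k^*\le t_{\rm cov}$.

Otherwise, apply Lemma 14 with $2s$ in place of $s$. By Lemma 13 we may take $p=\frac14e^{-18\xi}$. Also $m=\lceil2t_{\rm cov}/s\rceil\le3t_{\rm cov}/s=3\rho\xi$. Therefore
$$\frac{4m}{p}\le48\rho\,\xi\,e^{18\xi}\le\rho\,(e^{48\xi}-1)\,e^{18\xi}\le\rho\,(e^{66\xi}-1)\le k ,$$
where the last step uses the choice of $s$. This proves the claim. Since $H\ge1$,
$$t_k^*\le8s\le\frac{528H}{\log(1+k/\rho)}+72\sqrt H .\qquad∎$$

## References

[1] N. Alon, C. Avin, M. Koucký, G. Kozma, Z. Lotker and M. R. Tuttle, Many random walks are faster than one, *Combin. Probab. Comput.* 20 (2011), 481–502. arXiv:0705.0467.

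[2] V. Chvátal and L. Lovász, Every directed graph has a semi-kernel, in *Hypergraph Seminar*, Lecture Notes in Math. 411, Springer, 1974.

[3] K. Efremenko and O. Reingold, How well do random walks parallelize?, in *Proc. APPROX–RANDOM*, 2009.

[4] R. Elsässer and T. Sauerwald, Tight bounds for the cover time of multiple random walks, *Theoret. Comput. Sci.* 412 (2011), 2623–2641.

[5] M. K. Ganapathy and P. Tetali, A tight bound for the lamplighter problem, arXiv preprint, October 2006.

[6] J. Hermon and P. Sousi, Covering a graph with independent walks, arXiv:2104.00665.

[7] R. Z. Khas'minskii, On positive solutions of the equation $\mathfrak Au+Vu=0$, *Theory Probab. Appl.* 4 (1959), 309–318.

[8] L. Lovász and P. Winkler, Efficient stopping rules for Markov chains, in *Proc. 27th ACM STOC*, 1995.

[9] P. Matthews, Covering problems for Markov chains, *Ann. Probab.* 16 (1988), 1215–1228.

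[10] J. Nash, Continuity of solutions of parabolic and elliptic equations, *Amer. J. Math.* 80 (1958), 931–954.

[11] N. Rivera, T. Sauerwald and J. Sylvester, Multiple random walks on graphs: mixing few to cover many, *Combin. Probab. Comput.* 32 (2023), 594–637.

[12] H. Rost, The stopping distributions of a Markov process, *Invent. Math.* 14 (1971), 1–16.
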